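\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A Simple Truthful Mechanism for One-Sided Matching\\ with a Constant Approximation Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider one-sided matching without money, where each of $n$ agents with private cardinal values must receive one of $n$ items. Abebe, Cole, Gkatzelis, and Hartline (SODA 2020) compare truthful mechanisms, agent by agent, with the Nash bargaining solution. Their main theorem states that a factor of $O(2^{2\sqrt{\log n}})$ is achievable. We give a short, self-contained proof of this guarantee. The proof yields a constant factor, which they left as an open problem. Our mechanism sets aside one agent at a time instead of half of the market, and its analysis rests on first-order optimality and Markov's inequality. A change of mechanism is necessary: we show in an appendix that theirs can lose a polynomial factor.
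\end{abstract}

\section{Introduction}

In the house allocation problem of \citet{HZ79}, $n$ agents must be matched to $n$ items without payments. Agent $i$ privately knows her value $v_{i,j}\ge 0$ for each item $j$. A mechanism collects these values and draws a random perfect matching. It is \emph{truthful} if no agent can ever raise her expected value by lying. Truthfulness, symmetry, and Pareto efficiency are incompatible \citep{Z90}, so one looks for approximate guarantees.

\citet{ACGH20} proposed a demanding one. Their benchmark is the bargaining solution of \citet{N50}, with the uniformly random matching as the disagreement point. They ask that \emph{every} agent receive a good fraction of her benchmark utility, and they show that ordinal mechanisms lose a factor of at least $n-1$. Their main theorem states that a truthful mechanism, \emph{randomized partial improvement} (RPI), loses only a factor of $O(2^{2\sqrt{\log n}})$.

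RPI builds on the \emph{partial allocation} (PA) mechanism of \citet{CGG13}, which obtains truthfulness by withholding part of each agent's allocation. RPI replaces the withheld part with a uniformly random item. To have enough supply for this, it serves only a random half of the agents and then recurses on the others. Its analysis must therefore compare the bargaining solution with that of a market half as large. This is the hard step, because removing agents can hurt those who remain, and the harm can grow as it spreads through the market.

\subsection*{Our Results.}

We avoid this step by never removing more than one agent.

\begin{theorem}\label{thm:main}
There is a truthful mechanism that always outputs a perfect matching and that, for every $n$ and all nonnegative values, gives every agent at least $1/1000$ of her utility in the Nash bargaining solution with the uniform disagreement point.
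\end{theorem}

The model, the benchmark, and the approximation measure are those of \citet{ACGH20}. Theorem~\ref{thm:main} thus implies their guarantee and answers their question of whether a constant factor is possible. We have not optimized the constant.

The proof has two ideas. First, we run PA on all agents but one and charge the entire resulting imbalance to the agent who was left out. Her share of an item may then be as low as $-1$. However, each agent plays this role with weight only $1/n$, so her uniform share of $1/n$ covers the charge. Second, for a constant fraction of the choices of this agent, the others can do without her at a relative cost of $O(1/n)$ each. It follows in a few lines that none of them loses more than a constant factor in the new bargaining solution. The proof uses no recursion, no dual prices, and no iterated growth argument.

We prove the guarantee for a new mechanism, and it cannot be proved for RPI. The monotonicity bound of \citet{ACGH20} is derived for nonnegative values, but it is applied to values net of the disagreement utility, which can be negative. Appendix~\ref{app:rpi} gives instances on which RPI loses a factor of $\Omega(n^{1/25})$. Their monotonicity bound is correct for nonnegative values, and Appendix~\ref{app:mono} gives a shorter proof of it. Theorem~\ref{thm:main} depends on neither appendix.

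\paragraph{Structure.}
Sections~\ref{s:prelim} and~\ref{s:bench} introduce the model and the benchmark. Section~\ref{s:mech} defines and analyzes the mechanism, using a monotonicity theorem proved in Section~\ref{s:mono}. Section~\ref{s:related} discusses related work.

\section{Preliminaries}\label{s:prelim}

Let $N$ be the set of agents and let $P$ be the set of $n\times n$ doubly stochastic matrices. By the Birkhoff--von Neumann theorem, these are exactly the matrices of marginal probabilities of random perfect matchings. A mechanism is therefore a map from reported values to $P$. Row $p_i$ of $p\in P$ is the lottery of agent $i$.

For any vector $z\in\mathbb R^n$ we write $u_i(z)=\sum_j v_{i,j}z_j$. A mechanism is truthful if, whatever the others report, agent $i$ maximizes $u_i(p_i)$ by reporting her true values. We denote the uniform lottery by $\mu=(1/n,\dots,1/n)$ and its value to agent $i$ by $o_i=u_i(\mu)$.

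The \emph{gain} of agent $i$ from a lottery $z$ is $g_i(z)=u_i(z)-o_i$. There is one exception. An agent who values all items equally is called \emph{indifferent}, and for her we set $g_i\equiv1$. This simply omits her from the products below, which would otherwise vanish identically. In both cases $g_i$ is affine, and
\begin{equation}\label{eq:gain}
g_i(\mu)\ge 0,\qquad g_i(z)\ge -o_i\quad\text{for every lottery } z .
\end{equation}

\section{The Nash Bargaining Benchmark}\label{s:bench}

For a set $S\subseteq N$ and a compact convex set $Q\subseteq P$ containing the uniform matrix, let
\[
W(S,Q)=\max\Big\{\prod_{k\in S}g_k(x_k)\ :\ x\in Q,\ \ g_k(x_k)\ge0\text{ for all }k\in S\Big\}.
\]

\begin{definition}
The \emph{Nash bargaining solution} is a matrix $p^*$ attaining $W(N,P)$. A mechanism is a \emph{$\beta$-approximation} if its output $p$ satisfies $u_i(p_i)\ge u_i(p^*_i)/\beta$ for all values and all agents $i$.
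\end{definition}

In the degenerate case $W(N,P)=0$, we have $u_i(p^*_i)=o_i$ for all $i$.\footnote{Suppose $u_a(p^*_a)>o_a$. Average $p^*$ with the uniform matrix, so that all entries are positive. Let every other agent who is not indifferent give $a$ a tiny amount of her worst item in exchange for her best item. All gains are now positive, so $W(N,P)>0$.} Otherwise, the only property of bargaining solutions that we need is the standard first-order condition.

\begin{lemma}\label{lem:foc}
If $x$ attains $W(S,Q)>0$, then every $z\in Q$ satisfies
\[
\sum_{k\in S}\frac{g_k(z_k)}{g_k(x_k)}\le |S| .
\]
\end{lemma}

\begin{proof}
For small $\epsilon\ge0$, the matrix $(1-\epsilon)x+\epsilon z$ lies in $Q$ and gives positive gains to all of $S$, even if $z$ does not. The logarithm of the product of these gains has derivative $\sum_{k\in S}\big(g_k(z_k)/g_k(x_k)-1\big)$ at $\epsilon=0$. By the optimality of $x$, this is at most $0$.
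\end{proof}

\section{Leave-One-Out Improvement}\label{s:mech}

For an agent $d$, let $P^d=\{x\in P: x_d=\mu\}$ be the set of assignments in which $d$ keeps the uniform lottery. For each $d$, the mechanism runs PA on the other agents over $P^d$ and records the result as a trade away from $\mu$. Agent $d$ takes the opposite side of all these trades.

\begin{definition}
The \emph{leave-one-out improvement} (LOI) mechanism proceeds as follows, with all gains computed from the reports.
\begin{enumerate}
\item For each agent $d$, find a matrix $x^d$ attaining $W(N\setminus\{d\},P^d)$, breaking ties without using the report of $d$.
\item For each $d$ and each $i\ne d$, let
\[
f^d_i=\frac{\prod_{k\ne i,d}\,g_k(x^d_k)}{W(N\setminus\{i,d\},P^d)},
\]
or $f_i^d=0$ if the denominator is zero.
\item For each $d$, define the trades
\[
y^d_i=f^d_i\,(x^d_i-\mu)\quad\text{for } i\ne d,\qquad\qquad y^d_d=-\sum_{i\ne d}y^d_i .
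\]
\item Give each agent $i$ the lottery $\displaystyle p_i=\mu+\frac1{2n}\sum_{d\in N}y^d_i$.
\end{enumerate}
\end{definition}

Note that $0\le f^d_i\le1$, because $x^d$ is feasible for the maximization in the denominator.

\begin{theorem}\label{thm:truthful}
LOI outputs a doubly stochastic matrix and is truthful. An agent $i$ who reports truthfully has $u_i(y^d_i)\ge0$ for all $d\ne i$, and
\begin{equation}\label{eq:utility}
u_i(p_i)\ \ge\ \frac{o_i}{2}+\frac1{2n}\sum_{d\ne i}u_i(y^d_i).
\end{equation}
\end{theorem}

\begin{proof}
The rows and columns of each $y^d$ sum to $0$, so those of $p$ sum to $1$. For $d\ne i$ we have $y^d_{i,j}\ge-1/n$, while $y^i_{i,j}\ge-\sum_{k\ne i}x^i_{k,j}\ge-1$. Hence
\[
p_{i,j}\ \ge\ \frac1n-\frac1{2n}\Big(\frac{n-1}{n}+1\Big)\ \ge\ 0 .
\]
The bound $y^i_{i,j}\ge-1$ also gives $u_i(y^i_i)\ge-n\,o_i$, which proves~\eqref{eq:utility}.

An indifferent agent has value $0$ for every trade, so suppose that $i$ is not indifferent. Her report does not affect $y^i_i$. For $d\ne i$, it does not affect the denominator of $f^d_i$ either. If that denominator is zero, then $y^d_i=0$. Otherwise, with $g_i$ denoting her true gain,
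\[
u_i(y^d_i)=f^d_i\,g_i(x^d_i)=\frac{\prod_{k\ne d}\,g_k(x^d_k)}{W(N\setminus\{i,d\},P^d)} .
\]
Whatever she reports, $x^d$ lies in $P^d$ and gives nonnegative gains to all $k\ne i,d$. So the numerator is at most $W(N\setminus\{d\},P^d)$, evaluated with her true gain. A truthful report attains this nonnegative bound for all $d\neq i$ simultaneously.
\end{proof}

Next we bound what PA withholds. The additive loss of $o_i$ in the following lemma is harmless, because of the first term in~\eqref{eq:utility}.

\begin{lemma}\label{lem:pa}
If $W(N\setminus\{d\},P^d)>0$ and agent $i\ne d$ is not indifferent, then
$u_i(y^d_i)\ge\big(g_i(x^d_i)-o_i\big)/e$.
\end{lemma}

\begin{proof}
Write $r_k=g_k(x^d_k)>0$, and let $z$ attain $W(N\setminus\{i,d\},P^d)$. Lemma~\ref{lem:foc} and~\eqref{eq:gain} give
\[
\sum_{k\ne i,d}\frac{g_k(z_k)}{r_k}\ \le\ n-1+\frac{o_i}{r_i}.
\]
Applying $t\le e^{t-1}$ to each of these $n-2$ nonnegative terms, we get
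$1/f^d_i=\prod_{k\ne i,d}g_k(z_k)/r_k\le e^{1+o_i/r_i}$.
Therefore $u_i(y^d_i)=f^d_ir_i\ge e^{-1}(1-o_i/r_i)\,r_i$.
\end{proof}

It remains to compare $x^d$ with the benchmark. We prove the following theorem in Section~\ref{s:mono}.

\begin{theorem}\label{thm:mono}
Let $n\ge256$ and $W(N,P)>0$. There are at least $n/8$ agents $d$ such that $g_k(x^d_k)\ge g_k(p^*_k)/20$ for all $k\ne d$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:truthful}, LOI is feasible and truthful, and $u_i(p_i)\ge o_i/2$. This suffices if $n\le500$, since $u_i(p^*_i)\le n\,o_i$. It also suffices if $W(N,P)=0$ or $i$ is indifferent, since then $u_i(p^*_i)=o_i$.

In the remaining case, Theorem~\ref{thm:mono} provides at least $n/8-1\ge n/9$ agents $d\ne i$. For each of them Lemma~\ref{lem:pa} applies and gives $u_i(y^d_i)\ge(g_i(p^*_i)/20-o_i)/e$. All terms of the sum in~\eqref{eq:utility} are nonnegative, and $360e<1000$, so
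\[
u_i(p_i)\ \ge\ \frac{o_i}{2}+\frac1{18e}\Big(\frac{g_i(p^*_i)}{20}-o_i\Big)\ \ge\ \frac{o_i+g_i(p^*_i)}{1000}\ =\ \frac{u_i(p^*_i)}{1000}.\qedhere
\]
\end{proof}

\section{Approximate Utility Monotonicity}\label{s:mono}

We now prove Theorem~\ref{thm:mono}. Dividing a gain function by a positive constant changes no maximizer, so in this section we assume that $g_k(p^*_k)=1$ for all $k$.

When agent $d$ leaves with the lottery $\mu$, the others must absorb her benchmark lottery $p^*_d$. Let
\[
S_d=\{k\in N: g_k(p^*_d)\ge-1\}
\]
be the set of agents who do not strongly dislike that lottery. Note that $d\in S_d$.

\begin{lemma}\label{lem:many}
At least $n/8$ agents $d$ have $|S_d|\ge n/8$.
\end{lemma}

\begin{proof}
Let $\sigma_{k,d}=2-g_k(p^*_d)-g_d(p^*_k)$. Applying Lemma~\ref{lem:foc} to $p^*$, with $z$ obtained by exchanging rows $k$ and $d$, shows that $\sigma_{k,d}\ge0$. The rows of $p^*$ average to $\mu$ and $g_k(\mu)\ge0$, so the average of $\sigma_{k,d}$ over all $n^2$ ordered pairs is at most $2$.

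By Markov's inequality, at least half of the pairs have $\sigma_{k,d}\le4$. For such a pair, $k\in S_d$ or $d\in S_k$. Hence $\sum_d|S_d|\ge n^2/4$. The sets of size less than $n/8$ contribute at most $n^2/8$ to this sum, and every other set contributes at most $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Fix $d$ with $|S_d|\ge n/8$ and let $\alpha=1/|S_d|\le8/n$. We spread $p^*_d$ over $S_d$ by setting $z_d=\mu$ and, for $k\ne d$,
\[
z_k=\begin{cases}
(1-\alpha)\,p^*_k+\alpha\,p^*_d&\text{if }k\in S_d,\\
(1-\alpha)\,p^*_k+\alpha\,\mu&\text{if }k\notin S_d.
\end{cases}
\]
These rows are lotteries, and their sum is
\[
\mu+(1-\alpha)(n\mu-p^*_d)+(1-\alpha)\,p^*_d+(n\alpha-1)\,\mu=n\mu .
\]
So $z\in P^d$. Moreover, $g_k(z_k)\ge1-2\alpha\ge1-16/n>0$ for all $k\ne d$. In particular, the gains $r_k=g_k(x^d_k)$ are positive.

Apply Lemma~\ref{lem:foc} twice. Testing $p^*$ against $x^d$ (and using $g_d(\mu)\ge0$), and then testing $x^d$ against $z$, gives
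\[
\sum_{k\ne d}r_k\le n
\qquad\text{and}\qquad
\sum_{k\ne d}\frac1{r_k}\le\frac{n-1}{1-16/n}\le n+16 ,
\]
where the last step uses $n\ge256$. Adding the two inequalities yields
\[
\sum_{k\ne d}\Big(r_k+\frac1{r_k}-2\Big)\le18 .
\]
Every term of this sum is nonnegative, so $1/r_k\le20$ for all $k\ne d$. By Lemma~\ref{lem:many}, this holds for at least $n/8$ choices of $d$.
\end{proof}

\section{Further Related Work}\label{s:related}

The fractions $f^d_i$, their truthfulness, and the factor $1/e$ come from \citet{CGG13}. Lemma~\ref{lem:pa} adapts their bound to gains that may be negative. The idea of running PA relative to the uniform lottery, and of substituting that lottery for whatever PA withholds, is due to \citet{ACGH20}.

When money is available, excluding a random agent and making her the residual claimant is a known way to balance the budget \citep{F05,M09}. \citet{ACGH20} point out the analogy between this device and their random sampling. LOI applies it directly, with a vector of probabilities in place of money and with nonnegativity required only after averaging. The resulting formula consists of a uniform share, a bonus chosen by the agent, and a penalty determined by the others. This form also appears in the fractional rule of \citet{MTW26} for maximin-share fairness, where the bonus is a set of top-ranked goods.

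\citet{HV21} develop Nash bargaining as a general model for matching markets. \citet{TV24} show that, with a zero disagreement point, the bargaining solution is envy-free and incentive compatible up to a factor of $2$. The exchange inequality $\sigma_{k,d}\ge0$ in Lemma~\ref{lem:many} is in the same spirit as their bound on envy. We know of no earlier improvement or simplification of the guarantee of \citet{ACGH20} for exactly truthful mechanisms.

\section{Conclusion and Future Work}

Leaving out one agent at a time makes partial allocation compatible with perfect matchings, and it usually changes the bargaining solution little enough to preserve every agent's utility up to a constant. The best constant remains open. It would also be interesting to approximate each agent's gain over the uniform lottery, in addition to her utility. Our analysis does not do this, because the residual claimant may be charged up to $o_i/2$.

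\appendix

\section{Removing Many Agents with a Zero Disagreement Point}\label{app:mono}

This appendix reproves the upper bound on population non-monotonicity of \citet{ACGH20}, with a slightly smaller exponent. We keep their plan of showing that the set of harmed agents must grow. Dual prices reduce the growth step to one inequality.

\begin{proposition}
Suppose that values are nonnegative and that each agent has a positive value for some item. Let $p$ and $\bar p$ maximize $\prod_{i\in N}u_i$ and $\prod_{i\in S}u_i$ over $P$, where $S\subseteq N$. Then every $i\in S$ has
\[
u_i(p_i)/u_i(\bar p_i)\ \le\ 27\cdot3^{\sqrt{2\log_3n}}\ =\ O\big(2^{1.79\sqrt{\log_2 n}}\big).
\]
\end{proposition}

\begin{proof}
Scale values so that $u_i(p_i)=1$, and let $r_i=1/u_i(\bar p_i)$ for $i\in S$. Since values are nonnegative, both solutions remain optimal when row and column sums are only required to be at most $1$. The KKT conditions then give multipliers $t_j,q_i\ge0$ with $v_{i,j}\le t_j+q_i$, and with equality if $p_{i,j}>0$. Thus $q_i+\sum_jp_{i,j}t_j=1$. Likewise, there are $\bar t_j,\bar q_i\ge0$ with $r_iv_{i,j}\le\bar t_j+\bar q_i$ for $i\in S$, with equality if $\bar p_{i,j}>0$. Thus $\bar q_i+\sum_j\bar p_{i,j}\bar t_j=1$. Items with $\bar t_j>0$ are fully allocated to $S$.

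For $r>0$, let $\nu(r)=|\{i\in S:r_i\ge r\}|$ and $J=\{j:\bar t_j\ge r(1+t_j)\}$. If $k\in S$ holds part of an item $j\in J$ in $\bar p$, then $\bar t_j\le r_kv_{k,j}\le r_k(1+t_j)$, so $r_k\ge r$. Each agent spends at most $1$ at prices $\bar t$, so $\sum_{j\in J}\bar t_j\le\nu(r)$. On the other hand, an agent with $r_i\ge3r$ satisfies
\[
3r\ \le\ \sum_jp_{i,j}\,r_iv_{i,j}\ \le\ 1+\sum_jp_{i,j}\bar t_j\ \le\ 1+2r+\sum_{j\in J}p_{i,j}\bar t_j .
\]
Summing over these agents gives $(r-1)\,\nu(3r)\le\nu(r)$.

If $3^{s+1}\le r_i<3^{s+2}$ for an integer $s\ge1$, iteration gives $n\ge\nu(3)\ge\prod_{k=1}^s(3^k-1)\ge3^{s(s-1)/2}$. Hence $s\le1+\sqrt{2\log_3n}$.
\end{proof}

\section{A Lower Bound for Randomized Partial Improvement}\label{app:rpi}

RPI runs in rounds until only a constant number of agents remain. At the start of a round there are $\bar n$ agents and supplies $c_j\le1$ summing to $\bar n$. It samples half of these agents and finds an assignment $x$ of one unit to each of them, within the supplies, that maximizes the product of their gains over the lottery $c/\bar n$. A sampled agent $i$ leaves with the lottery $\frac{f_i}2x_i+(1-\frac{f_i}2)\,c/\bar n$, where $f_i\le1$ is her PA fraction.

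\begin{proposition}
For infinitely many $n$, the approximation factor of RPI is $\Omega(n^{1/25})$.
\end{proposition}

\begin{proof}
Let $T$ be a large power of two and $n=T^5$. The items are a special item $s$, a set $J$ of size $2T^2$, a set $R$ with one item per agent of type D, and a set $Z$ of all other items. The agents and their values are as follows. At most $T^3$ items lie outside $R$.
\begin{center}
\begin{tabular}{cccccc}
\toprule
type & number & $s$ & $J$ & $R$ & $Z$\\
\midrule
A & $2T$ & 1 & 0 & 0 & 0\\
B & $T^3/2$ & 0 & 1 & 0 & 0\\
C & $T^2$ & 2 & $1+1/T$ & 1 & 0\\
D & all others & 0 & 0 & 1 & 0\\
\bottomrule
\end{tabular}
\end{center}

\emph{The benchmark.} Divide $s$ equally among type A. Give each type C agent a unit of $J$, and divide the rest of $J$ equally among type B. Give $R$ to type D, and complete the lotteries of types A and B with $Z$. The gains are $g_A\sim1/(2T)$, $g_B\sim2/T$, $g_C\sim1/T$, and $g_D=\Theta(T^{-2})$.

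Set prices $t_s=1/g_A$, $t_J=t_R=1/g_B$, and $t_Z=0$. For large $T$, each agent $i$ holds only items maximizing $v_{i,j}/g_i-t_j$. For type C, this quantity is $o(T)$ on $s$, about $T/2$ on $J$, smaller on $R$ than on $J$, and $0$ on $Z$; the other types are immediate. So the assignment maximizes $\sum_iu_i/g_i$ over $P$, and by concavity of the logarithm it is the bargaining solution. Type A therefore receives all of $s$ in the benchmark.

\emph{The early rounds.} In every round the supplies, the gains, and the fractions $f_i$ are positive. Indeed, positive supplies let all sampled agents gain, which makes every $f_i$ positive, and then no supply is exhausted.

Consider a round $r$ with $\theta=2^{-r}\ge T^{-1/2}$. Its sample is a uniformly random set of $\theta n$ agents, and $\bar n=2\theta n$. By Chebyshev's inequality, with probability $1-O(T^{-3/2})$ the sample contains at least $\theta T^3/4$ agents of type B and at least $\theta T^2/2$ of type C. Assume this, and write $\hat g$ for the gains in $x$. The supply of $R$ is at least $\bar n-T^3>\theta n$, so $x$ leaves some of $R$ unallocated.

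We claim that some sampled agent $k$ of type C has $\hat g_k\le8/(\theta T^2)$. There are two cases.
\begin{itemize}
\item No type C agent holds any of $J$. Then some such agent $k$ holds at most $2/(\theta T^2)$ of $s$, so her utility is at most $1+2/(\theta T^2)$. Her disagreement utility is at least $1-T^3/\bar n=1-1/(2\theta T^2)$, and the claim follows.
\item Some type C agent $k$ holds part of $J$. Pick a type B agent $b$ who holds at most $8/(\theta T)<1$ of $J$. Agent $k$ could pass a small amount $\epsilon$ of $J$ to $b$ and take unallocated $R$ instead. Then $k$ loses $\epsilon/T$ and $b$ gains $\epsilon$. Optimality gives $\hat g_k\le\hat g_b/T\le8/(\theta T^2)$.
\end{itemize}

Any sampled agent $a$ of type A holds part of $s$. She could pass $\epsilon$ of it to $k$ and take unallocated $R$ instead. Then $a$ loses $\epsilon$, and $k$, who gives up an item other than $s$, gains at least $\epsilon/2$. Optimality gives $\hat g_a\le2\hat g_k=O(T^{-3/2})$. So $a$ leaves with at most $c_s/\bar n+\hat g_a/2=O(T^{-3/2})$ of $s$. Including the failure probabilities, the $2T$ agents of type A receive a total of $O(T^{-1/2})$ of $s$ in expectation over all these rounds.

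\emph{The late rounds.} In each round, every sampled agent takes at least $c_s/(2\bar n)$ of $s$, so $c_s$ shrinks by a factor of at least $4/3$. After the $\lfloor\frac12\log_2T\rfloor$ early rounds, only $O(T^{-1/5})$ of $s$ remains.

In total, type A receives $O(T^{-1/5})=O(n^{-1/25})$ of $s$ in expectation. Some agent of type A thus receives only an $O(n^{-1/25})$ fraction of her benchmark utility.
\end{proof}

\end{document}
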